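\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\PU{\mathrm{PU}}
\def\IC{\mathrm{IC}}
\def\dlog{\,\mathrm{d}\!\log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
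\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Ep}{\sEnd^{\mathrm{par}}}
\newcommand{\Es}{\sEnd^{\mathrm{spar}}}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\title[A power saving in the Plancherel density theorem]{A power saving in the Plancherel density theorem over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Betti numbers of the Hecke kernels for $\GL_n$ over a function field, with generic tame ramification, grow polynomially in the highest weight. If the genus or the number of ramified points is large in terms of $n$, we deduce that the Satake parameters at any given unramified rational place equidistribute as the field of constants grows, with a discrepancy bounded by a negative power of the size of the family.
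\end{abstract}

\maketitle

\section{Introduction}

The density principle of Sauvageot \cite{Sau97}, whose proof was completed by Takanashi \cite{Tak25}, turns asymptotic formulas for traces of Hecke operators into the equidistribution of local components of automorphic representations. See \cite{Ser97} and \cite{Shi12} for Plancherel density theorems of this kind. The principle gives no rate of convergence, and the known rates are slow. For the eigenvalues of $T_p$ on cusp forms of weight $k$ and level $N$, the discrepancy from the Plancherel measure is $O_p(1/\log kN)$ by \cite{MS09}; see also \cite{GJS99} and \cite{SZ22}. It is an open question whether the logarithm can be replaced by a power \cite{BDS23}. In this paper, we obtain such a power saving for $\GL_n$ over function fields, when the field of constants grows.

The logarithm has a simple origin. To see the spectrum at scale $\epsilon$, one needs the Hecke operators attached to highest weights $\lambda$ of size up to $1/\epsilon$, and the number of terms in the trace formula is exponential in $\lambda$. Over a function field, the difficulty reappears in the form of Betti numbers. Sawin and Templier \cite{ST21} expressed Hecke kernels by perverse sheaves, for families with a supercuspidal component. Their estimates contain a sum of Betti numbers $C_\lambda$ whose dependence on $\lambda$ is left unknown. General bounds such as \cite{Kat01} are exponential in the number of variables, which here is proportional to the size of $\lambda$.

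Let $X$ be a curve of genus $g$ over $\F_q$, let $S$ be a set of $r$ rational points, and let $x$ be another rational point. Let $\cF$ be the family of cuspidal representations of $\GL_n$ which are unramified outside $S$ and have a given generic tame type at $S$, see Definition \ref{def:family}. For regular types, this is the set of Frobenius-fixed local systems with given local monodromy. Its cardinality is studied in \cite{Del15} and \cite{Yu23}, following \cite{Dri81}. Each $\pi\in\cF$ has a Satake parameter $\theta_x(\pi)$, which is a conjugacy class in $\PU(n)$. We bound the relevant Betti numbers by a polynomial in $\lambda$, see Theorem \ref{thm:betti}. If $\max(g,r)\geq n^2e^{n^2}$, we deduce in Theorem \ref{thm:density} that
\[
 \Bigl|\sum_{\pi\in\cF}\tr V(\theta_x(\pi))\Bigr|\leq C\,(\dim V)^A\,q^{-1/2}\,\abs{\cF}
\]
for every non-trivial irreducible representation $V$ of $\PU(n)$, where $C$ and $A$ depend only on $n,g,r$. The estimate holds at every point $x$. Deligne's theorem \cite{Del80} can give cancellation on average over $x$, but it gives none at a single point. We prove nothing about number fields, or about growing level with $q$ fixed.

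The main idea is to use the integrability of the Hecke correspondences. The operator of weight $\lambda$ occurs in the $L$-th power of the minuscule Hecke operator with multiplicity at least $n^LL^{-O(1)}$, for some $L$ of order $\abs{\lambda}^2$. It is therefore enough to bound the size of this power by $n^LL^{O(1)}$, with the exact base $n$. By perversity, the size is measured by Euler characteristics. These can only increase when we lift to characteristic $0$ and move the $L$ modifications to distinct points. There they count the zeros of a logarithmic one-form. A zero is a Higgs bundle, together with one of the $n$ sheets of its spectral curve above each of the $L$ points, subject to a bounded number of conditions. This gives the required bound, see Theorem \ref{thm:euler}. To identify the limiting measure, we observe that its Fourier coefficients are non-negative integers. Such a measure is the Haar measure once finitely many of them vanish, see Proposition \ref{prop:larsen}.

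Several ingredients come from earlier work. Proposition \ref{prop:clean} is a tame analog of the cleanness theorem of \cite{ST21}. The relation between Euler characteristics and critical points is classical, see \cite{Huh13}, and the action of Hecke correspondences on Hitchin fibers is studied in \cite{DP12}. The passage from Euler characteristics to Betti numbers follows \cite{Kat01} and \cite{SFFK23}.

The final section contains two applications. The first is the power saving for the discrepancy, which shows in particular that only $O(\abs{\cF}^{1-\delta})$ members of $\cF$ can share a Satake parameter at $x$. The second is a proof of the Ramanujan bound for these forms which uses neither shtukas nor base change.

\subsection{Notation and assumptions}

We fix integers $n\geq2$, $g\geq0$, $r\geq1$ with $2g-2+r>0$ and $nr\geq3$, and we set
\[
 D=n^2(g-1)+1+rn(n-1)/2.
\]
Except in Section \ref{sec:euler}, constants depend only on $n,g,r$ unless we say otherwise. Some statements require the hypothesis
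\begin{equation}\label{eq:H}
 \max(g,r)\geq n^2e^{n^2}.
\end{equation}

\begin{itemize}
\item A \emph{marked curve} $(X,S,x)$ over a field $k$ consists of a smooth projective geometrically connected curve of genus $g$, a set $S$ of $r$ rational points, and a rational point $x\notin S$. We set $\Omega=\Omega^1_X(S)$.
\item A \emph{selection} is a family $I=(I_s)_{s\in S}$ of non-empty proper subsets of $\{1,\dots,n\}$, all of the same cardinality. A family $\chi=(\chi_{s,i})_{s\in S,\,1\leq i\leq n}$ of characters of $k^\times$, or of Kummer sheaves of finite order on $\Gm$, is \emph{generic} if $\prod_{s,i}\chi_{s,i}=1$ and $\chi_I=\prod_s\prod_{i\in I_s}\chi_{s,i}\neq1$ for every selection $I$.
\item A family $\zeta=(\zeta_{s,i})$ in $k$ is \emph{generic} if it satisfies the additive version of these conditions and $\zeta_{s,i}\neq\zeta_{s,j}$ for $i\neq j$. Since $nr\geq3$, such families exist when $k$ is infinite.
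\item The letter $\lambda$ denotes a weight $\lambda_1\geq\dots\geq\lambda_n$ with $\sum\lambda_i=0$, and $\abs{\lambda}=\max\abs{\lambda_i}$. Let $V_\lambda$ be the corresponding representation of $\PGL_n(\C)$ and $\tr_\lambda$ its character. We have $\abs{\lambda}<\dim V_\lambda\leq(1+2\abs{\lambda})^{n^2}$. Let $\mu$ be the Haar probability measure on $\PU(n)$.
\item We use $\Ql$-sheaves, with $\ell$ invertible in $k$, and we fix $\Ql\cong\C$. All functors are derived. For a complex $P$ on $Y$, let $b(Y,P)$ be the total dimension and $\Eu(Y,P)$ the Euler characteristic of $H^*_c(Y_{\bar k},P)$.
\end{itemize}

\section{The space of parabolic bundles}

\begin{definition}
A \emph{parabolic bundle} is a vector bundle $E$ of rank $n$ on $X$ with a complete flag in the fiber at each $s\in S$. A map $\varphi\colon E'\to E$ is \emph{parabolic} if it respects the flags. It then induces maps $a_{s,i}(\varphi)$ between the graded lines. Let $\Ep E$ be the sheaf of parabolic endomorphisms, and let $\Es E$ be the subsheaf on which all the $a_{s,i}$ vanish. A \emph{Higgs field} is a section $\theta$ of $\Ep E\otimes\Omega$, and its \emph{residue} is the family $(a_{s,i}(\mathrm{res}_s\theta))$.
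\end{definition}

The stack $\cB$ of parabolic bundles is smooth of dimension $D-1$, and its degree zero part is geometrically irreducible. By Serre duality, $H^0(\Ep E\otimes\Omega)$ is dual to $H^1(\Es E)$, and $H^1(\Es E\otimes\Omega)$ is dual to $H^0(\Ep E)$.

Let $E_1\subset E$ be a subbundle with quotient $E_2$. The local splittings which are compatible with the flags form a torsor under a subsheaf of $\sHom(E_2,E_1)$ containing $\sHom(E_2,E_1)(-S)$. Thus $E$ splits as a parabolic bundle if
\begin{equation}\label{eq:split}
 H^1(X,\sHom(E_2,E_1)(-S))=0.
\end{equation}

\begin{construction}
By \eqref{eq:split}, consecutive Harder--Narasimhan slopes of a geometrically indecomposable parabolic bundle differ by at most $2g-2+r$. We can therefore fix $b_0$, depending only on $n,g,r$, such that $E(b_0x)$ is globally generated with vanishing $H^1$ for every such $E$ of degree zero. Let $Q$ be the scheme of all parabolic bundles $E$ of degree zero with these two properties, together with a basis of $H^0(E(b_0x))\cong k^N$. It is a $\GL_N$-torsor over an open substack of $\cB$, and it is smooth, quasi-projective and geometrically irreducible of dimension
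\[
 d=D-1+N^2.
\]
We write $E_y$ for the bundle given by $y\in Q$.
\end{construction}

In the rest of this section, $k$ is algebraically closed.

\begin{lemma}\label{lem:irreducible}
The characteristic polynomial of a Higgs field with generic residue $\zeta$ is irreducible over $k(X)$. In particular, the Higgs field preserves no non-zero proper subbundle.
\end{lemma}

\begin{proof}
The sum of the roots of a proper monic factor is a section of $\Omega$ with residues $\sum_{i\in I_s}\zeta_{s,i}$, for some selection $I$. This contradicts the residue theorem.
\end{proof}

\begin{lemma}\label{lem:general}
Assume \eqref{eq:H} and set $\kappa_0=\lfloor e^{n^2-1}\rfloor$. For $y$ in a dense open subset $Q^\circ$ of $Q$, every section of $(\Ep E_y)(\kappa_0x)$ is scalar, that is, lies in $H^0(\cO(\kappa_0x))\cdot\mathrm{id}$.
\end{lemma}

\begin{proof}
The condition is open, so it suffices to find one parabolic bundle of degree zero which satisfies it.

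Suppose that $r\geq n^2(\kappa_0+1)+\kappa_0$. We take $E=\cO^n$, for which $h^0((\sEnd E)(\kappa_0x))\leq n^2(\kappa_0+1)$, and we choose the flags one at a time. If a non-scalar section $\varphi$ preserves the flags chosen so far, then $\varphi(s)$ is scalar for at most $\kappa_0$ points $s$. So at some unused point there is a flag which $\varphi$ does not preserve. Each such choice lowers the dimension, and the process ends as required.

Otherwise $g\geq2\kappa_0+2$. Take line bundles $L_1,\dots,L_n$ of degree zero with $H^0(L_iL_j^{-1}(\kappa_0x))=0$ for $i\neq j$, and let $E_0=\bigoplus L_i$. A non-zero $f\in H^0(\cO(\kappa_0x))$ maps $H^1(L_iL_j^{-1})$ onto $H^1(L_iL_j^{-1}(\kappa_0x))$, which has dimension $g-1-\kappa_0>\kappa_0$. As $f$ varies in a projective space of dimension at most $\kappa_0$, there are classes $\xi_{ij}\in H^1(L_iL_j^{-1})$ killed by no such $f$. Deform $E_0$ over a smooth curve in the direction $(\xi_{ij})$. The limit of the spaces $H^0((\sEnd E_t)(\kappa_0x))$ consists of diagonal matrices $(f_i)$ which extend to first order. This means $(f_i-f_j)\xi_{ij}=0$, so they are scalar. Hence a general $E_t$, with arbitrary flags, has the required property.
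\end{proof}

The next argument is modeled on \cite{CB04}.

\begin{lemma}\label{lem:codim}
Assume \eqref{eq:H}. Let $Z\subset Q$ be an irreducible, locally closed, $\GL_N$-stable subset of codimension $c>0$, consisting of indecomposable bundles with $h^0(\Ep E)=1+u$. Then $u<c$.
\end{lemma}

\begin{proof}
Fix a generic $\zeta$, and let $\cH$ be the stack of parabolic bundles of degree zero with a Higgs field of residue $\zeta$. The flags are determined by the Higgs field. The characteristic polynomials lie in an affine space under $\bigoplus_{i=1}^nH^0(\Omega^{\otimes i}(-S))$, which has dimension $D$. The spectral curves have arithmetic genus $D$ and planar singularities, and they are integral by Lemma \ref{lem:irreducible}. The fiber of $\cH$ over such a curve is the stack of torsion-free sheaves of rank one and fixed degree \cite{BNR89}, which is irreducible of dimension $D-1$ by \cite{AIK77}. Thus $\dim\cH\leq2D-1$, and at most one irreducible component has this dimension.

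The obstruction to the existence of a Higgs field of residue $\zeta$ on $E$ is the linear form $\psi\mapsto\sum\zeta_{s,i}a_{s,i}(\psi)$ on $H^0(\Ep E)$. It vanishes if $E$ is indecomposable, since then $\psi$ is the sum of a scalar and a nilpotent element. In this case the Higgs fields form an affine space of dimension $h^1(\Ep E)=D+u$. So the part of $\cH$ over $Z/\GL_N$ has dimension $2D-1-c+u$. By Lemma \ref{lem:general}, the general bundle has $u=0$, and it gives a component of dimension $2D-1$. The part over $Z/\GL_N$ is not dense in this component, so its dimension is smaller.
\end{proof}

\section{The Hecke kernels}

\subsection{The family of cusp forms}

Let $k=\F_q$, let $F=k(X)$, and let $\chi$ be a generic family of characters of $k^\times$. Let $K\subset\GL_n(\A_F)$ be the product of the Iwahori subgroups at $S$ and the groups $\GL_n(\cO_v)$ for $v\notin S$. We regard $\chi$ as a character of $K$.

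\begin{definition}\label{def:family}
Let $\cF$ be the family of cuspidal representations $\pi$ of $\GL_n(\A_F)$ with $\pi^{K,\chi}\neq0$, taken modulo twists by the characters $t^{\deg\circ\det}$ and counted with multiplicity $\dim\pi^{K,\chi}$. Let $\theta_x(\pi)$ be the image in $\PGL_n(\C)$ of the Satake parameter of $\pi_x$.
\end{definition}

By \cite{Laf02}, $\theta_x(\pi)$ is a conjugacy class of $\PU(n)$. Moreover, $\pi$ corresponds to an irreducible local system $\sigma_\pi$ on $X\setminus S$, compatibly with twists, whose inertia at $s$ has semisimplification $\bigoplus_i\chi_{s,i}$. If the $\chi_{s,i}$ are distinct for each $s$, the multiplicities in $\cF$ are equal to $1$.

Let $\cA$ be the space of functions on the degree zero part of $\GL_n(F)\backslash\GL_n(\A_F)$ which transform under $K$ by $\chi$. Let $T_\lambda$ be the Hecke operator at $x$ whose Satake transform is $\tr_\lambda$. It preserves the degree.

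\begin{lemma}\label{lem:spectral}
The space $\cA$ is finite dimensional, and
\[
 \tr(T_\lambda\mid\cA)=\sum_{\pi\in\cF}\tr_\lambda(\theta_x(\pi)).
\]
\end{lemma}

\begin{proof}
Let $\cA'$ be the space of $(K,\chi)$-equivariant functions on the whole of $\GL_n(F)\backslash\GL_n(\A_F)$ which are invariant under a central uniformizer at $x$. Let $f\in\cA'$, and let $P$ be the standard parabolic subgroup of type $(m,n-m)$. We have $\GL_n(\A_F)=\bigcup_wP(\A_F)wK$, where $w$ runs over families of permutation matrices at $S$. The constant term $f_P$ is left invariant under $z=\mathrm{diag}(t1_m,1_{n-m})$ for $t\in k^\times$. Hence
\[
 f_P(pw)=f_P(pzw)=\chi_I(t)f_P(pw)
\]
for a selection $I$ depending on $w$, and so $f_P=0$. Thus $\cA'$ consists of cusp forms. It is finite dimensional, and it is the direct sum of the spaces $\pi^{K,\chi}$.

The $n$-th roots of unity act on $\cA'$ by twisting, with invariants $\cA$. It remains to see that they permute the representations $\pi$ freely. If not, some $\sigma_\pi$ is geometrically reducible. The determinant of a proper geometric subsystem is tame, so the product of its local monodromies is trivial. This product is some $\chi_I$, a contradiction.
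\end{proof}

\subsection{Cleanness}

In this subsection, $k$ is algebraically closed of any characteristic, and $\chi$ is a generic family of Kummer sheaves.

\begin{construction}
Let $\cP$ be the stack of triples $(E',E,[\varphi])$, where $\varphi\colon E'\to E$ is a non-zero parabolic map taken up to scalars. It is projective over $\cB\times\cB$. For points $x_1,\dots,x_L$ of $X\setminus S$, let $\cW\subset\cP$ be the locus where $\varphi$ is injective and $\det\varphi$ has divisor $\sum x_j$. It is closed in the locus where $\varphi$ is injective, and it is contained in the locus where no $a_{s,i}(\varphi)$ vanishes. Hence it is affine over $\cB\times\cB$.

A \emph{chart} is a variety $Y$ with a smooth morphism to $\cB\times\cB$ and trivializations of the graded lines of both bundles. We write $f\colon W\to Y$ for the pullback of $\cW$. The ratios of the $a_{s,i}$ are units on $W$. Since $\prod\chi_{s,i}=1$, the local system $\cL_\chi=\bigotimes a_{s,i}^*\chi_{s,i}$ is defined on $W$. We consider two cases, and a complex $\cS$ on $W$ in each.
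\begin{enumerate}
\item[(a)] All the $x_j$ are equal to $x$, and $\cS=\IC_\nu$ for a partition $\nu$ of $L$ with at most $n$ parts. This is the intersection complex of the Schubert variety of type $\nu$, perverse on the affine Grassmannian, evaluated at the relative position of $\varphi$ at $x$.
\item[(b)] The $x_j$ are distinct, and $\cS=\Ql[L(n-1)]$. Here $W$ is smooth.
\end{enumerate}
The stack of triples $(E',E,\varphi)$ is fibered over $\cB$, with spaces of sublattices as fibers. Since $\dim\cB=D-1$ and we divide by scalars, $\cS[\dim Y-D]$ is perverse on $W$ in both cases.
\end{construction}

\begin{lemma}\label{lem:boundary}
Let $p\in\cP(k)$ be a point at which $\varphi$ is not injective. There exist smooth morphisms $u_1,u_2\colon\cC\to\cP$, representable by schemes, and a point $p'\in\cC(k)$ with $u_1(p')=p$, which have the following properties.
\begin{enumerate}
\item The triples given by $u_1$ and $u_2$ are canonically isomorphic outside a point $z\notin S\cup\{x_1,\dots,x_L\}$, and $u_1^{-1}(\cW)=u_2^{-1}(\cW)$.
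\item Write $u_2(p')=(E_1',E_1,[\varphi_1])$. There are a selection $I$ and a one-parameter group $\gamma$ of parabolic automorphisms of $E_1'$ such that $\varphi_1\gamma(t)=\varphi_1$, and $a_{s,i}(\gamma(t))$ is equal to $t$ for $i\in I_s$ and to $1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be the generic rank of $\varphi$ at $p$, so $0<\rho<n$. Choose $z$ as in (1) such that $\varphi(z)$ has rank $\rho$, and let $m$ be a large integer. Let $\cC$ classify a triple together with a quotient $G$ of $E|_{mz}$, locally free of rank $\rho$ on the divisor $mz$, such that $E'\to G$ is surjective. Let $u_1$ forget $G$. Let $u_2$ be the restriction of $\varphi$ to
\[
 E_1'=\ker(E'\to G)\longrightarrow E_1=\ker(E\to G).
\]
The original triple is recovered from the new one by giving $E'/E_1'$. This can be any direct summand of rank $\rho$ of $E_1'(mz)|_{mz}$ which $\varphi_1$ maps isomorphically onto a direct summand of $E_1(mz)|_{mz}$. Thus both $u_1$ and $u_2$ are open in Weil restrictions of Grassmannian bundles, and they are smooth. Since $E'/E_1'\cong E/E_1$, the determinants of $\varphi$ and $\varphi_1$ have the same divisor. This proves (1).

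At $p$, the image of $\varphi$ is a subbundle near $z$. We define $p'$ by choosing $G$ onto which this subbundle maps isomorphically over $mz$. Then $E_1'$ is an extension of $(E'/\ker\varphi)(-mz)$ by $\ker\varphi$. For large $m$, it splits as a parabolic bundle by \eqref{eq:split}. We let $\gamma(t)$ act by $t$ on $\ker\varphi$ and by $1$ on the complement.
\end{proof}

\begin{proposition}\label{prop:clean}
In both cases, the map $f_!(\cS\otimes\cL_\chi)\to f_*(\cS\otimes\cL_\chi)$ is an isomorphism, and $f_!(\cS\otimes\cL_\chi)[\dim Y-D]$ is perverse.
\end{proposition}

\begin{proof}
Let $j\colon\cW\to\cP$ be the inclusion. As $\cP$ is proper over $\cB\times\cB$, the first assertion follows if the stalk of $\mathcal{J}=j_*(\cS\otimes\cL_\chi)$ vanishes at each point $p$ where $\varphi$ is not injective. A change of trivializations twists $\cL_\chi$ by a local system from the base, so we may check this on the torus torsor over $\cP$ which trivializes the graded lines.

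The complex $\cS\otimes\cL_\chi$ depends only on the triple near $S$ and the $x_j$. By Lemma \ref{lem:boundary} (1) and smooth base change, the stalks of $\mathcal{J}$ at $p$ and at $u_2(p')$ are isomorphic. Starting from $u_2(p')$, rescale the trivializations of $E_1'$ indexed by $I$ by $t\in\Gm$. By Lemma \ref{lem:boundary} (2), the resulting family over $\Gm$ is isomorphic to a constant family, so the pullback of $\mathcal{J}$ is constant. By equivariance, this pullback is also the stalk tensored with $\chi_I^{\pm1}\neq1$. So the stalk is zero.

Since $f$ is affine, $f_!$ is left and $f_*$ is right $t$-exact by Artin's theorem. This gives the second assertion.
\end{proof}

\subsection{The trace formula}

\begin{construction}\label{con:kernel}
Given $\lambda$, we set
\[
 \kappa=\max(1,\abs{\lambda}^2),\qquad L=n\kappa,\qquad \nu=\lambda+(\kappa,\dots,\kappa).
\]
Let $U\subset Q$ be an open subset on which the graded lines are trivialized. We make $U\times U$ a chart by $E=E_y$ and $E'=E_{y'}(-\kappa x)$, and in case (a) we set
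\[
 \cK_\lambda=f_!(\IC_\nu\otimes\cL_\chi).
\]
On the diagonal, the $a_{s,i}(\varphi)$ do not depend on the trivializations. So the same formula defines a complex $\cK^\Delta_\lambda$ on $Q$, whose restriction to $U$ is the restriction of $\cK_\lambda$ to the diagonal. Over $\F_q$, we normalize $\IC_\nu$ to be pure of weight $0$. Then $\cK_\lambda^\Delta$ is mixed of weights at most $0$.
\end{construction}

If $E'$ is decomposable, scaling one summand gives an action of $\Gm$ on the fiber of $f$ which preserves $\IC_\nu$ and twists $\cL_\chi$ by some $\chi_I$. Therefore
\begin{equation}\label{eq:decomposable}
 \text{the stalks of $\cK_\lambda$ vanish at decomposable bundles.}
\end{equation}

\begin{lemma}\label{lem:trace}
Over $k=\F_q$, we have
\[
 \tr(T_\lambda\mid\cA)=\frac{q-1}{\abs{\GL_N(k)}}\sum_i(-1)^i\tr\bigl(\mathrm{Frob}\mid H^i_c(Q_{\bar k},\cK^\Delta_\lambda)\bigr).
\]
\end{lemma}

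\begin{proof}
We view $\cA$ as a space of functions on parabolic bundles of degree zero with trivialized graded lines. By the geometric Satake equivalence \cite{Zhu17}, $T_\lambda$ is given by the trace function $\tau$ of $\IC_\nu$. (Other conventions replace $\chi$ by its inverse or $\lambda$ by its dual, which is harmless.) Hence
\[
 \tr(T_\lambda\mid\cA)=\sum_E\frac{1}{\abs{\Aut E}}\sum_\varphi\tau(\varphi)\prod_{s,i}\chi_{s,i}(a_{s,i}(\varphi)),
\]
where $\varphi\colon E(-\kappa x)\to E$ runs over the parabolic maps whose determinant has divisor $Lx$. The inner sum is $q-1$ times the trace function of $\cK_\lambda^\Delta$. By the argument for \eqref{eq:decomposable}, only bundles occurring in $Q$ contribute. Each of them occurs $\abs{\GL_N(k)}/\abs{\Aut E}$ times in $Q(k)$, and we apply the Grothendieck trace formula.
\end{proof}

\section{On the Euler characteristic of a Hecke correspondence}\label{sec:euler}

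In this section, $k=\C$. We fix a marked curve and an open subset $U\subset Q$ on which the graded lines are trivialized, with a closed embedding $U\subset\Gm^m$. Using the coordinates and their inverses, we embed $U\times U$ in $\A^M$, where $M=4m$. Constants in this section depend on these data only.

Let $Y\subset U\times U$ be the complement of at most $M$ affine hyperplanes. Let $\kappa\geq1$ and $L=n\kappa$, and make $Y$ a chart by $E=E_y$ and $E'=E_{y'}(-\kappa x)$. Let $x_1,\dots,x_L$ be distinct points outside $S\cup\{x\}$. They define a smooth affine variety $W$ over $Y$.

\begin{theorem}\label{thm:euler}
We have $\abs{\Eu(W,\Ql)}\leq Cn^LL^A$.
\end{theorem}

\subsection{A logarithmic one-form}

The torus coordinates of $U\times U$ and the equations of the hyperplanes are units $t_1,t_2,\dots$ on $Y$, and they embed $Y$ as a closed subvariety of a torus. For general complex numbers $\alpha_i$ and a generic family $\zeta$, we set
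\[
 \omega_Y=\sum_i\alpha_i\dlog t_i,\qquad \omega=\omega_Y+\sum_{s,i}\zeta_{s,i}\dlog a_{s,i}.
\]
Since $\sum\zeta_{s,i}=0$, this is a one-form on $W$. Let $V(\omega)$ be its scheme of zeros.

\begin{lemma}\label{lem:zeros}
The scheme $V(\omega)$ is finite of length $\abs{\Eu(W,\Ql)}$.
\end{lemma}

\begin{proof}
Let $\overline{\cW}$ be the closure of $\cW$ in $\cP$, and let $\overline W$ be its pullback to $Y$. We use a log resolution which commutes with smooth morphisms \cite[Theorems 3.35 and 3.36]{Kol07}. It gives a smooth variety $\widetilde W$, projective over $\overline W$, in which $W$ is the complement of a normal crossing divisor. We complete $\widetilde W$ to a smooth projective variety with the same property. Then $\omega$ is a section of the logarithmic cotangent bundle, whose top Chern number is $\pm\Eu(W,\Ql)$. It suffices to show that this section does not vanish at any boundary point $w$. Indeed, $V(\omega)$ is then both projective and affine, hence finite, and its length is that Chern number.

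Suppose that $w\notin\widetilde W$. As $\widetilde W$ is proper over $Y$, some $t_i$ has a zero or a pole along a boundary component through $w$. For general $\alpha_i$, the residue of $\omega$ along this component is non-zero. So $\omega(w)\neq0$.

Now suppose that $w\in\widetilde W$. At its image $p$ in $\cP$, the map $\varphi$ is not injective, and we apply Lemma \ref{lem:boundary}. The scheme $Z=\overline W\times_{\cP,u_1}\cC$ is smooth over $\overline W$, and $u_2$ gives a smooth morphism $Z\to\overline{\cW}$. We still write $p'$ for the point of $Z$ given by $p'$ and the image of $w$. A section of the relative tangent bundle of $Z\to\overline{\cW}$ is a vector field $\xi$ on $Z$, together with a trivialization of the first order deformation of the triple along $\xi$. The derivative of $\gamma$ is an element of the fiber of this bundle at $p'$. We extend it to a section near $p'$. Then $\xi(p')=0$.

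The trivialization acts on the graded lines by regular functions. Hence, for a local representative of $[\varphi]$, we have
\[
 \xi(a_{s,i})=(\eta_{s,i}+\eta)\,a_{s,i},
\]
where $\eta$ and $\eta_{s,i}$ are regular near $p'$. Up to a common sign, $\eta_{s,i}(p')$ is $1$ for $i\in I_s$ and $0$ otherwise. Thus $\omega(\xi)=\omega_Y(\xi)+\sum\zeta_{s,i}\eta_{s,i}$ is regular near $p'$, and its value there is $\pm\sum_s\sum_{i\in I_s}\zeta_{s,i}\neq0$.

By functoriality, the resolution $\widetilde Z$ of $Z$ is both the pullback of $\widetilde W$ and the pullback under $u_2$ of a resolution of the stack $\overline{\cW}$. By the second description, $\xi$ lifts to a vector field on $\widetilde Z$ tangent to the boundary. Its pairing with $\omega$ is non-zero at every point above $p'$. By the first description, one of these points lies above $w$. So $\omega(w)\neq0$.
\end{proof}

\subsection{Counting the zeros}

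Over $U\times\Gm^{nr}$ we have the family $E_y$ with rescaled trivializations. Its Kodaira--Spencer map is a surjection onto $H^1(\Es E_y)$. The dual map is an injection
\[
 \iota_y\colon H^0(\Ep E_y\otimes\Omega)\longrightarrow T_y^*U\oplus\C^{nr},
\]
whose second component is the residue, up to sign. We write $\omega_Y=(\omega_1,\omega_2)$ according to the two factors of $U\times U$.

\begin{lemma}\label{lem:higgs}
A point $(y,y',[\varphi])$ of $W$ with values in a local Artin $\C$-algebra lies in $V(\omega)$ if and only if there are Higgs fields $\theta$ on $E_y$ and $\theta'$ on $E_{y'}$ such that
\begin{equation}\label{eq:critical}
 \iota_y(\theta)=(\omega_1,\zeta),\qquad\iota_{y'}(\theta')=(-\omega_2,\zeta),\qquad\theta\varphi=\varphi\theta'.
\end{equation}
These Higgs fields are unique.
\end{lemma}

\begin{proof}
Let $W^\sharp$ be the space of $(y,y',\varphi,\tau,\tau')$, where $\varphi$ represents a point of $W$ and $\tau,\tau'\in\Gm^{nr}$ satisfy $a_{s,i}(\varphi)=\tau_{s,i}/\tau'_{s,i}$. It is a torus torsor over $W$, and $\omega$ pulls back to the restriction of the form
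\[
 \omega^\sharp=\omega_Y+\sum\zeta_{s,i}(\dlog\tau_{s,i}-\dlog\tau'_{s,i})
\]
on $Y\times\Gm^{2nr}$. The deformations of the inclusion $E'\subset E$, with trivialized graded lines and with the $x_j$ fixed, are classified by $H^1(\cE)$, where $\cE=\Es E\cap\Es E'$. So the tangent vectors of $Y\times\Gm^{2nr}$ which lift to $W^\sharp$ are those whose Kodaira--Spencer class lies in the image of
\[
 H^1(\cE)\longrightarrow H^1(\Es E)\oplus H^1(\Es E').
\]
The Kodaira--Spencer map is surjective. Hence $\omega^\sharp$ kills these vectors if and only if it comes from a pair $(\theta,-\theta')$ which kills this image. By Serre duality, the last condition says that $\theta$ and $\theta'$ agree as sections of $\cE^\vee\otimes\Omega^1_X$, that is, $\theta\varphi=\varphi\theta'$. The argument is valid over an Artin ring, as $H^1$ commutes with base change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
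We bound the length of $V(\omega)$ by B\'ezout's theorem.

\emph{Step 1: the variables.} Let $\cG$ be the affine scheme of quadruples $(y,y',\theta,\theta')$, where $y,y'\in U$ and $\theta,\theta'$ are Higgs fields on $E_y,E_{y'}$. We fix a closed embedding $\cG\subset\A^{m_0}$. After clearing denominators, the first two conditions in \eqref{eq:critical} are equations of bounded degree on $\cG$.

At a point of $V(\omega)$, the discriminant of $\theta$ is a section of $\Omega^{\otimes n(n-1)}$ which does not vanish on $S$. So the set $J$ of indices $j$ for which it vanishes at $x_j$ has bounded cardinality. There are $L^{O(1)}$ such sets. We fix $J$ and consider the corresponding part $V_J$ of $V(\omega)$.

For $j\notin J$, we choose a basis of the fiber of $\Omega$ at $x_j$, and we let $\beta_j$ be the eigenvalue of $\theta(x_j)$ on the cokernel of $\varphi(x_j)$. Writing $\mathrm{adj}$ for the adjugate matrix, we have on $V_J$
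\begin{gather}
 \det(\beta_j-\theta(x_j))=0,\label{eq:sheet}\\
 \mathrm{adj}(\beta_j-\theta(x_j))\,\varphi(x_j)=0.\label{eq:adj}
\end{gather}
For $j\in J$, we use a fixed embedding of the universal bundle as a subbundle of some $\cO(b_3x)^{N_3}$. We choose a linear map $\sigma\colon\C^{N_3}\to\C^n$ which is bijective on the fiber of $E_y$ at $x_j$ for each of the finitely many pairs $(y,j)$ that occur. There is then a unique linear form $v_j\in\PP^{n-1}$ with
\begin{equation}\label{eq:covector}
 v_j\,\sigma\,\varphi(x_j)=0.
\end{equation}

\emph{Step 2: elimination of $\varphi$.} Let $\cM$ be the bundle on $X\times\cG$ of parabolic maps $E_{y'}\to E_y$. Let $\Phi$ be the bundle map $\varphi\mapsto\theta\varphi-\varphi\theta'$ on $\cM$. We fix a surjection $\cO(-b_1x)^{N_1}\to\cM^\vee$, and we complete it to a presentation
\[
 \cO(-b_2x)^{N_2}\to\cO(-b_1x)^{N_1}\to\operatorname{coker}\Phi^\vee\to0.
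\]
This does not depend on $\kappa$. After any base change, the sections of $\cM(\kappa x)$ with $\theta\varphi=\varphi\theta'$ form the kernel of the transposed map
\[
 H^0(\cO((\kappa+b_1)x))^{N_1}\longrightarrow H^0(\cO((\kappa+b_2)x))^{N_2}.
\]
This is a linear system in $R=O(L)$ unknowns whose coefficients have bounded degree on $\cG$. Over the affine scheme $(X\setminus\{x\})\times\cG$, the bundle $\cM$ is a direct summand of $\cO^{N_1}$. Hence \eqref{eq:adj} and \eqref{eq:covector} are further linear equations in the same unknowns. Their coefficients have bounded degree on $\cG$, uniformly in $x_j$, and degree less than $n$ in $\beta_j$ and $v_j$. Let
\[
 \Sigma\subset\A^{m_0}\times(\A^1)^{L-\abs{J}}\times(\PP^{n-1})^{J}
\]
be the scheme defined by the equations of $\cG$, the first two conditions in \eqref{eq:critical}, the equations \eqref{eq:sheet}, and the $R\times R$ minors of the whole linear system. All these equations have degree at most $\Delta=O(L)$ in each factor.

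\emph{Step 3: comparison.} Lemma \ref{lem:higgs} gives a morphism $V_J\to\Sigma$. We claim that it is a closed immersion and that its image consists of isolated points. Consider a complex point of $\Sigma$ in the open set where $(y,y')\in Y$, the eigenvalues of $\theta(x_j)$ are distinct for $j\notin J$, and $\sigma$ is bijective on the fibers at $x_j$ for $j\in J$. The linear system has a non-zero solution $\varphi$. Any such solution is injective by Lemma \ref{lem:irreducible}. Its determinant vanishes at every $x_j$ by \eqref{eq:adj} and \eqref{eq:covector}, so it has divisor $\sum x_j$ for degree reasons. Thus $(y,y',[\varphi])$ lies in $V(\omega)$, and it determines the given point of $\Sigma$. So this open part of $\Sigma$ is finite.

We have also seen that $a_{s,1}(\varphi)\neq0$ for every non-zero solution, where $s\in S$ is fixed. So a solution is determined by $a_{s,1}(\varphi)$. The same then holds over a local Artin ring. Hence $V_J\to\Sigma$ is a monomorphism from a finite scheme, and the claim follows.

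\emph{Step 4: the count.} The equations \eqref{eq:sheet} cut out a scheme which, at the points of $V_J$, is smooth of bounded dimension $m_1=m_0+(n-1)\abs{J}$. We homogenize the remaining equations to multidegree $(\Delta,\dots,\Delta)$. Then $m_1$ general linear combinations of them form a system of parameters at each of these points. By B\'ezout's theorem in $\PP^{m_0}\times(\PP^1)^{L-\abs{J}}\times(\PP^{n-1})^J$ \cite[Chapter 12]{Ful98}, the length of $V_J$ is at most the degree of
\[
 \prod_{j\notin J}(ch+nh_j)\cdot\bigl(\Delta(h+h_1+\dots+h_L)\bigr)^{m_1}.
\]
Here $h$ and $h_j$ are the hyperplane classes, and $c\geq1$ is a constant. The second factor is $\Delta^{m_1}$ times a sum of $(L+1)^{m_1}$ monomials. Each of them pairs non-trivially with at most one monomial of the first factor, whose coefficient is at most $c^{m_0}n^L$. So $V_J$ has length at most $n^LL^{O(1)}$ times a constant. We sum over $J$ and apply Lemma \ref{lem:zeros}.
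\end{proof}

\section{A variant of Larsen's alternative}

Larsen's alternative \cite{Kat04} recognizes a compact group from a few moments. We need a version for measures which are not known to come from a subgroup. The proof is a linear programming argument in the style of \cite{CE03}.

\begin{proposition}\label{prop:larsen}
Let $\mu'$ be a conjugation invariant probability measure on $\PU(n)$ such that each $m_\lambda=\int\tr_\lambda\,d\mu'$ is a non-negative integer. Suppose that $m_\lambda=0$ whenever $1<\dim V_\lambda\leq e^{n^2-1}$. Then $m_\lambda=0$ for all $\lambda\neq0$.
\end{proposition}

\begin{proof}
Put $a=n^2-1$. A bi-invariant metric on $\PU(n)$ has non-negative Ricci curvature. Its heat kernel is $p_t=\sum_\lambda(\dim V_\lambda)e^{-tc_\lambda}\tr_\lambda$, where $c_\lambda>0$ for $\lambda\neq0$. The Li--Yau inequality \cite{LY86} gives $\partial_tp_t+\frac{a}{2t}p_t\geq0$. Integrating against $\mu'$, we obtain
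\[
 \sum_\lambda m_\lambda(\dim V_\lambda)\Bigl(\frac{a}{2t}-c_\lambda\Bigr)e^{-tc_\lambda}\geq0.
\]
Suppose that $m_\lambda\geq1$ for some $\lambda\neq0$. Choose such a $\lambda$ with $c_\lambda$ minimal, and take $t=a/c_\lambda$. The trivial representation contributes $c_\lambda/2$. The weight $\lambda$ contributes at most $-(c_\lambda/2)e^{-a}\dim V_\lambda$, and no other term is positive. Hence $\dim V_\lambda\leq e^a$, which contradicts the hypothesis.
\end{proof}

\section{The Plancherel density theorem}

The goal of this section is the following bound.

\begin{theorem}\label{thm:betti}
For every marked curve over an algebraically closed field of positive characteristic, every generic $\chi$ and every $\lambda$, we have
\[
 b(Q,\cK_\lambda^\Delta)\leq C(1+\abs{\lambda})^A.
\]
The constants $C$ and $A$ depend only on $n,g,r$.
\end{theorem}

We postpone its proof, and first deduce the density theorem from it.

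\begin{theorem}\label{thm:density}
Assume \eqref{eq:H}. For every $q$, every marked curve over $\F_q$ and every generic $\chi$, we have $\abs{\cF}=q^D+O(q^{D-1/2})$ and
\[
 \Bigl|\sum_{\pi\in\cF}\tr_\lambda(\theta_x(\pi))\Bigr|\leq C\abs{\lambda}^Aq^{D-1/2}\qquad(\lambda\neq0).
\]
All constants depend only on $n,g,r$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:betti} implies Theorem \ref{thm:density}]
We first bound the cohomological degrees. We stratify $Q_{\bar k}$ by irreducible $\GL_N$-stable subsets on which $u=h^0(\Ep E)-1$ and the dimensions of the stalks of $\cK_\lambda^\Delta$ are constant, in such a way that $Q^\circ$ is a union of strata. Let $Z$ be a stratum of codimension $c$ on which $\cH^i(\cK_\lambda^\Delta)\neq0$. By \eqref{eq:decomposable}, it consists of indecomposable bundles.

Take an open subset $U$ meeting $Z$, as in Construction \ref{con:kernel}. The support of $\cH^i(\cK_\lambda)$ contains all pairs $(y,y')\in U\times U$ with $y\in Z$ and $E_{y'}\cong E_y$. These pairs form a set of dimension
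\[
 (d-c)+(N^2-1-u)=2d-D-c-u.
\]
By Proposition \ref{prop:clean}, the support has dimension at most $2d-D-i$. Thus $i\leq c+u$. If $c>0$, Lemma \ref{lem:codim} gives $i\leq2c-1$, so $Z$ contributes to $H^*_c(Q_{\bar k},\cK^\Delta_\lambda)$ only in degrees at most $2(d-c)+2c-1=2d-1$. If $c=0$, then $u=0$ and $i\leq0$, so $Z$ contributes only in degrees at most $2d$.

By \cite{Del80}, the group $H^i_c$ has integer weights at most $i$. Let $q^d\omega_{\lambda,j}$, for $1\leq j\leq m_\lambda$, be the Frobenius eigenvalues of weight $2d$. They all occur in the even degree $2d$. Lemmas \ref{lem:spectral} and \ref{lem:trace} and Theorem \ref{thm:betti} give
\begin{equation}\label{eq:main}
 q^{-D}\sum_{\pi\in\cF}\tr_\lambda(\theta_x(\pi))=\sum_{j=1}^{m_\lambda}\omega_{\lambda,j}+O\bigl((1+\abs{\lambda})^Aq^{-1/2}\bigr).
\end{equation}

Suppose that $\abs{\lambda}\leq\kappa_0$. A point $[\varphi]$ in the support of $\IC_\nu$ is a rational endomorphism of $E_y$ with a pole of order at most $\abs{\lambda}$ at $x$. If $y\in Q^\circ$, it is a scalar function by Lemma \ref{lem:general}. The condition on its determinant forces this function to be constant. So the restriction of $\cK^\Delta_\lambda$ to $Q^\circ$ is the stalk of $\IC_\nu$ at the point of type $(\kappa,\dots,\kappa)$. This stalk is $\Ql$ for $\lambda=0$, and it lies in negative degrees otherwise. The complement of $Q^\circ$ contributes only weights less than $2d$. It follows that $m_0=1$ and $\omega_{0,1}=1$, which gives the formula for $\abs{\cF}$. It also follows that $m_\lambda=0$ for $0<\abs{\lambda}\leq\kappa_0$.

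It remains to show that $m_\lambda=0$ for all $\lambda\neq0$. We extend the constants to $\F_{q^m}$ and compose $\chi$ with the norm. This does not change the geometric objects, so \eqref{eq:main} holds for the new family with $q^m$ and $\omega_{\lambda,j}^m$ in place of $q$ and $\omega_{\lambda,j}$. By simultaneous approximation and a diagonal argument, we can let $m\to\infty$ along a sequence such that $\omega^m_{\lambda,j}\to1$ for all $\lambda$ and $j$. Along this sequence, the distributions of the classes $\theta_x(\pi)$ converge to a probability measure $\mu'$ with $\int\tr_\lambda\,d\mu'=m_\lambda$. Since $\abs{\lambda}<\dim V_\lambda$, Proposition \ref{prop:larsen} applies and completes the proof.
\end{proof}

We turn to Theorem \ref{thm:betti}, for which we need three lemmas.

\begin{lemma}\label{lem:sections}
Let $P$ be a perverse sheaf on $\A^M$ over an algebraically closed field. Let $H_1,\dots,H_M$ be generic affine hyperplanes, defined over an algebraically closed extension. For every affine subspace $\Lambda$, we have
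\[
 b(\Lambda,P)\leq C_M\max_{J\subset\{1,\dots,M\}}\Bigl|\Eu\Bigl(\A^M\setminus\bigcup_{j\in J}H_j,\,P\Bigr)\Bigr|,
\]
where $C_M$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $\Lambda_j=H_1\cap\dots\cap H_j$ and $b_j=b(\Lambda_j,P)$. The complexity of $P$ in the sense of \cite{SFFK23} is $\max_jb_j$. By \cite[Theorem 5.1]{SFFK23}, the total Betti number of a tensor product on $\PP^M$ is at most a constant depending on $M$ times the product of the complexities. Taking the constant sheaf on the closure of $\Lambda$ as the second factor, we obtain $b(\Lambda,P)\ll_M\max_jb_j$.

The complex $P_j=P|_{\Lambda_j}[-j]$ is perverse, so $H^i_c(\Lambda_j,P_j)=0$ for $i<0$. For $i>0$, this group is a quotient of a Tate twist of $H^{i-1}_c(\Lambda_{j+1},P_{j+1})$. This is the dual of the weak Lefschetz theorem for generic affine hyperplanes \cite[Corollary 3.4.1]{Kat93}. Hence $b_j\leq\abs{\Eu(\Lambda_j,P)}+2b_{j+1}$, with $b_{M+1}=0$. Finally, $\Eu(\Lambda_j,P)$ is an alternating sum of $2^j$ of the Euler characteristics in the statement.
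\end{proof}

\begin{lemma}\label{lem:tableaux}
With $L$ and $\nu$ as in Construction \ref{con:kernel}, the multiplicity $f^\nu$ of the representation of highest weight $\nu$ in $(\C^n)^{\otimes L}$ satisfies
\[
 f^\nu\geq e^{-n}(L+n)^{-n^2-n}\,n^L.
\]
\end{lemma}

\begin{proof}
Put $l_i=\nu_i+n-i$. The formula $f^\nu=L!\prod_{i<j}(l_i-l_j)/\prod_il_i!$ gives $f^\nu\geq(L+n)^{-n^2}L!/\prod\nu_i!$. The standard entropy bound for multinomial coefficients gives
\[
 \frac{L!}{\prod\nu_i!}\geq(L+1)^{-n}\,n^L\exp\Bigl(-\sum_i\nu_i\log\frac{\nu_i}{\kappa}\Bigr).
\]
Since $\log t\leq t-1$, the last sum is at most $\sum\nu_i\lambda_i/\kappa=\sum\lambda_i^2/\kappa\leq n$.
\end{proof}

In the next lemma, $R$ is a strictly henselian discrete valuation ring of mixed characteristic with algebraically closed residue field. The subscripts $0$ and $\eta$ denote the special and the geometric generic fibers. We are given a marked curve over $R$, an open subscheme $U\subset Q$ with trivialized graded lines, and an open subscheme $Y\subset U\times_RU$ which is closed in a split torus. We are also given sections $x_1,\dots,x_L$ which are distinct in the generic fiber and which all specialize to $x$.

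\begin{lemma}\label{lem:specialization}
Let $\chi$ be a generic family of Kummer sheaves on the special fiber. Then
\[
 f^\nu\,\abs{\Eu(Y_0,\cK_\lambda)}\leq\abs{\Eu(W_\eta,\Ql)}.
\]
\end{lemma}

\begin{proof}
Let $W'$ be the $R$-scheme of points $(y,y',[\varphi])$ together with a chain of subsheaves $E=E_0\supset E_1\supset\dots\supset E_L=\varphi(E')$, where $E_{j-1}/E_j$ has length one and is supported at $x_j$. The stack of chains is an iterated projective bundle over $\cB$, and $Y$ is smooth over $\cB\times\cB$. So $W'$ is smooth over $R$. We have $W'_\eta=W_\eta$. The map $W_0'\to W_0$ is proper. By the geometric Satake equivalence, the direct image of $\Ql[L(n-1)]$ under this map is $\bigoplus_{\nu'}\IC_{\nu'}^{\oplus f^{\nu'}}$, where $\nu'$ runs over the partitions of $L$ with at most $n$ parts. The Kummer sheaves lift to $R$.

We use the generic vanishing theorem \cite[\S2.3]{GL96} in the following form. Let $P$ be a perverse sheaf on a torus. Choose the components of a Kummer sheaf $\rho$ on the torus successively, each outside a finite set. Then $H^*_c(P\otimes\rho)\to H^*(P\otimes\rho)$ is an isomorphism, and so both sides are concentrated in degree $0$. We may take $\rho$ of $\ell$-power order. It is then trivial modulo $\ell$, so the dimension is $\Eu(P)$. In particular $\Eu(P)\geq0$.

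We choose one $\rho$ which works for the finitely many perverse sheaves on $Y_0$ and $Y_\eta$ given by Proposition \ref{prop:clean}, and we put $\cL=\cL_\chi\otimes\rho$. By that proposition, the map $H^*_c(W'_0,\cL)\to H^*(W_0',\cL)$ is an isomorphism, and both sides have dimension at least $f^\nu\abs{\Eu(Y_0,\cK_\lambda)}$. For the same reason, $H^*_c(W_\eta,\cL)$ is concentrated in one degree, so its dimension is $\abs{\Eu(W_\eta,\Ql)}$. Since $W'$ is smooth over $R$, the nearby cycles of $\cL$ are its restriction to $W_0'$. The isomorphism above therefore factors through the specialization maps \cite[XIII, 2.1]{SGA7}:
\[
 H^*_c(W'_0,\cL)\to H^*_c(W_\eta,\cL)\to H^*(W_\eta,\cL)\to H^*(W'_0,\cL).
\]
The first arrow is thus injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Choose a smooth affine $\Z$-scheme $\fM$ of finite type with a smooth surjection onto the stack of marked curves. The schemes $Q$ form a separated scheme of finite type over $\fM$. We cover it by finitely many affine open subsets $U$, each lying over one connected component of $\fM$, on which the graded lines are trivial. We may assume that each $U$ is closed in a split torus over $\fM$, because for any coordinate $t$, one of $t$ and $t+1$ is invertible near a given point. The intersections of these open subsets have the same properties. By the Mayer--Vietoris spectral sequence, it suffices to bound $b(U_0,\cK^\Delta_\lambda)$ for each of these finitely many $U$, where $U_0$ is the fiber at a geometric point of $\fM$ of positive characteristic.

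We embed $U_0\times U_0$ in $\A^M$ as in Section \ref{sec:euler}. The diagonal is its intersection with a linear subspace, and $\cK_\lambda$ is perverse up to shift. By Lemma \ref{lem:sections}, it suffices to bound $\abs{\Eu(Y_0,\cK_\lambda)}$, where $Y_0$ is the complement in $U_0\times U_0$ of at most $M$ hyperplanes, over an algebraically closed extension.

Let $\fN$ be the scheme, over the relevant component of $\fM$, which parametrizes $L$ points of $X\setminus S$ and the equations of the hyperplanes. It is integral and smooth over $\Z$. Our data, with all $L$ points equal to $x$, give a geometric point of $\fN$. Its local ring is dominated by a discrete valuation ring with the same fraction field, which we enlarge to a ring $R$ as in Lemma \ref{lem:specialization}. In the generic fiber, the $x_j$ are distinct from each other and from $x$.

We fix once and for all an embedding in $\C$ of the function field of each component of $\fM$, and we extend it to the function field of $\fN$. Then $W_\eta$ is a variety of the kind considered in Theorem \ref{thm:euler}, for one of finitely many fixed choices of the complex curve and of $U$. By that theorem and Lemmas \ref{lem:tableaux} and \ref{lem:specialization},
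\[
 \abs{\Eu(Y_0,\cK_\lambda)}\leq\frac{Cn^LL^A}{f^\nu}\leq Ce^nL^A(L+n)^{n^2+n}.
\]
Since $L=n\max(1,\abs{\lambda}^2)$, this is bounded by a polynomial in $\abs{\lambda}$.
\end{proof}

\section{Applications}

\subsection{The discrepancy and the multiplicities}

We fix a bi-invariant metric on $\PU(n)$. For a subset $B$, let $\partial_\epsilon B$ be the $\epsilon$-neighborhood of its boundary. The conjugacy classes of $\PU(n)$ form the spherical tempered dual of $\mathrm{SL}_n(F_x)$. By Macdonald's formula, the Plancherel measure has density $1+O(1/q)$ with respect to $\mu$. So either measure may be used below.

\begin{corollary}
Assume \eqref{eq:H}, and suppose that $\cF$ is not empty. There is $\delta>0$, depending only on $n,g,r$, such that the following hold.
\begin{enumerate}
\item For every Lipschitz class function $\phi$ on $\PU(n)$,
\[
 \frac{1}{\abs{\cF}}\sum_{\pi\in\cF}\phi(\theta_x(\pi))=\mu(\phi)+O\bigl(\Lip(\phi)\,q^{-2\delta}\bigr).
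\]
\item For every conjugation invariant Borel set $B$,
\[
 \Bigl|\frac{\#\{\pi\in\cF:\theta_x(\pi)\subset B\}}{\abs{\cF}}-\mu(B)\Bigr|\leq\mu(\partial_{q^{-\delta}}B)+O(q^{-\delta}).
\]
The right-hand side is $O(q^{-\delta})$, uniformly, if $B$ comes from a convex subset of the Weyl alcove.
\item At most $O(\abs{\cF}^{1-\delta/D})$ members of $\cF$ have the same parameter $\theta_x(\pi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $q$ is large. Let $p_t$ be the heat kernel, with $t\leq1$. Then $\phi*p_t$ differs from $\phi$ by $O(t^{1/2}\Lip(\phi))$. For $\lambda\neq0$, the coefficient of $\tr_\lambda$ in $\phi*p_t$ is $O(e^{-tc_\lambda}\Lip(\phi))$, and $c_\lambda\gg\abs{\lambda}^2$. By Theorem \ref{thm:density}, the error in (1) is
\[
 O\bigl(\Lip(\phi)\,(t^{1/2}+q^{-1/2}t^{-(A+n)/2})\bigr).
\]
We take $t=q^{-1/(A+n+1)}$ and obtain (1) with $\delta=1/(4(A+n+1))$.

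For (2), we apply (1) to a majorant and a minorant of $\mathbf{1}_B$ which have Lipschitz constant $q^\delta$ and agree with $\mathbf{1}_B$ outside $\partial_{q^{-\delta}}B$. For convex sets, we have $\mu(\partial_\epsilon B)=O(\epsilon)$ by the Weyl integration formula. Part (3) is the case where $B$ is a single conjugacy class.
\end{proof}

\subsection{The Ramanujan bound}

The proofs of Theorem \ref{thm:betti} and Lemma \ref{lem:trace} use neither \cite{Laf02} nor \eqref{eq:H}. They are strong enough to recover the Ramanujan bound of \cite{Laf02} for the space $\cA$. In \cite{ST21}, the lack of control on $C_\lambda$ is overcome by assuming base change.

\begin{proposition}
Suppose that the operators $T_\lambda$ act on a non-zero vector of $\cA$ by $\tr_\lambda(\theta)$, where $\theta\in\PGL_n(\C)$ is semisimple. Then $\theta$ is conjugate to an element of $\PU(n)$.
\end{proposition}

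\begin{proof}
We fix $q$. By perversity, the degrees, and hence the weights, of $H^*_c(Q_{\bar k},\cK_\lambda^\Delta)$ are bounded above independently of $\lambda$. So $\tr(T_\lambda\mid\cA)$ has polynomial growth in $\lambda$. The adjoint of $T_\lambda$ is the operator attached to $V_\lambda^\vee$. Decomposing $V_\lambda\otimes V_\lambda^\vee$, we see that $\abs{\tr_\lambda(\theta)}^2\leq\tr(T_\lambda T_\lambda^*\mid\cA)$ also has polynomial growth.

The function $h\mapsto\tr\mathrm{Ad}(h^m)$ is bounded by $n^2$ on $\PU(n)$. It is therefore an integral combination of the characters $\tr_\lambda$ with $\abs{\lambda}\leq m$, in which the squares of the coefficients sum to at most $n^4$. Thus $\tr\mathrm{Ad}(\theta^m)$ grows polynomially in $m$. It follows that every eigenvalue of $\mathrm{Ad}(\theta)$ has absolute value at most $1$. These eigenvalues are the ratios of the eigenvalues of $\theta$, so the latter all have the same absolute value.
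\end{proof}

\end{document}
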